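\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
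\newcommand{\cV}{\mathcal V}
\newcommand{\tb}{\mathsf b}
\newcommand{\tf}{\mathsf f}
\newcommand{\tg}{\mathsf g}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Leray's self-similar singularities for a drift-diffusion equation with pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct backward self-similar singularities, of exactly the form proposed by Leray, for the unforced system
\[
u_t+b\cdot\nabla u-\Delta u=\nabla p,\qquad \nabla\cdot u=0,\qquad b=m(D)(-\Delta)^{-\gamma/2}u
\]
in $\R^3$. Here $m$ is a suitable smooth scalar symbol, homogeneous of degree zero, which can be taken equal to $1$ outside a set of directions of arbitrarily small measure. For $\gamma=0$ this shows that the theorem of Tsai excluding such singularities for the Navier--Stokes equations does not follow from scaling, transport structure and the local energy identity. The construction works for every $0\le\gamma<1/2$ and also gives blowup from smooth compactly supported data. The threshold $1/2$ is sharp, by the H\"older estimate of Silvestre and Vicol.
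\end{abstract}

\section{Introduction}

A basic question about the system
\begin{equation}\label{e:dd}
u_t+b\cdot\nabla u-\Delta u=\nabla p,\qquad \nabla\cdot u=\nabla\cdot b=0
\end{equation}
is how much regularity follows from its structure alone. If the pressure and the constraint on $u$ are dropped, a drift with $|b|\le C/|x|$ cannot prevent H\"older continuity, however large $C$ is \cite{FV,SSSZ}. With the pressure present, Silvestre and Vicol \cite{SV} showed that H\"older norms are propagated whenever $b$ belongs to one of a family of scale invariant spaces with finite time exponent, for instance $L^2_tBMO_x$. At the endpoint $L^\infty_tM^{-1}_x$ of this family, which contains all drifts with $|b|\le C/|x|$, their result needs a smallness condition.

The interest of such estimates comes from nonlinear problems, where $b$ is determined by $u$. We study the drifts
\begin{equation}\label{e:law}
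b=m(D)\Lambda^{-\gamma}u,\qquad \Lambda=(-\Delta)^{1/2},\qquad m\in\cM,
\end{equation}
in $\R^3$. Here $\cM$ is the set of smooth functions $m:S^2\to\mathbb C$ with $m(-\omega)=\overline{m(\omega)}$, extended to be homogeneous of degree zero. Thus $b$ is the convolution of $u$ with a real, scalar, homogeneous kernel. The choice $m=1$, $\gamma=0$ gives the Navier--Stokes equations. Every system in this class is translation invariant, has the scaling symmetry $u\mapsto\lambda^{1+\gamma}u(\lambda x,\lambda^2t)$, and satisfies the local energy identity
\begin{equation}\label{e:energy}
(\partial_t-\Delta)\tfrac12|u|^2+\nabla\cdot\big(\tfrac12|u|^2\,b-p\,u\big)+|\nabla u|^2=0 .
\end{equation}
The energy is critical when $\gamma=1/2$. In that case $\|b\|_{BMO}\le C\|\nabla u\|_{L^2}$, and the estimate of \cite{SV} gives global regularity for every $m$. See \cite{OT,Ali,BMR} for related results on Leray-$\alpha$ models.

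For $\gamma<1/2$, the simplest singularity compatible with the scaling is
\begin{equation}\label{e:ss}
u(x,t)=(1-t)^{-\frac{1+\gamma}2}\,U\Big(\frac{x}{\sqrt{1-t}}\Big).
\end{equation}
Leray \cite{Le} proposed it for the Navier--Stokes equations. It was excluded there by Ne\v cas, R\r u\v zi\v cka and \v Sver\'ak \cite{NRS} for $U\in L^3$, and by Tsai \cite{Ts} for a class of profiles that includes $|U|\le C/\jb y$. Both proofs use a maximum principle for the total head pressure, which depends on the identity $b=u$. Our main result is that Leray's singularities appear as soon as the drift law is changed, in a suitable way, on a small set of directions.

\begin{thm}\label{t:main}
Let $0\le\gamma<1/2$, $m_0\in\cM$ and $\eps>0$. There exist $m\in\cM$ with
\[
\big|\{\omega\in S^2: m(\omega)\ne m_0(\omega)\}\big|<\eps,\qquad \|m-m_0\|_{H^{-2}(S^2)}<\eps,
\]
and a smooth divergence-free field $U\not\equiv0$ with
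\begin{equation}\label{e:decay}
|U(y)|+\jb y|\nabla U(y)|\le C\jb y^{-1-\gamma},
\end{equation}
such that \eqref{e:ss} solves \eqref{e:dd}--\eqref{e:law} on $\R^3\times(-\infty,1)$.
\end{thm}

The profile has infinite energy, but the same singularity is reached from compactly supported data.

\begin{thm}\label{t:finite}
Let $m$ and $U$ be given by Theorem~\ref{t:main}. There are $\delta>0$ and a divergence-free $u_0\in C_c^\infty(\R^3)$ such that the solution of \eqref{e:dd}--\eqref{e:law} with datum $u_0$ belongs to $C([0,1);H^k)$ for all $k$ and satisfies
\[
\big\|(1-t)^{\frac{1+\gamma}2}u(\sqrt{1-t}\,\cdot\,,t)-U\big\|_{L^4}\le C(1-t)^\delta .
\]
In particular $\|u(t)\|_{L^\infty}\ge c(1-t)^{-(1+\gamma)/2}$ as $t\to1$.
\end{thm}

\begin{remark}
By \eqref{e:decay}, the drift of the self-similar solution obeys $|b|\le C/(|x|+\sqrt{1-t})$. So the smallness condition at the endpoint in \cite{SV} cannot be removed, even when $b$ is a scalar Calder\'on--Zygmund operator applied to $u$. The analogue of the Liouville conjecture for bounded ancient solutions \cite{KNSS} also fails in this class.
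\end{remark}

\begin{remark}
We prove nothing about $m=1$ itself. Our symbols are complex valued and not explicit, and $m-m_0$ is not small in $L^\infty$. If the condition on the set $\{m\ne m_0\}$ is dropped, $m(D)$ can be taken to be a polynomial in the Riesz transforms.
\end{remark}

The closest earlier results concern other models with an energy identity. Plech\'a\v c and \v Sver\'ak \cite{PS} studied self-similar singularities, in dimension greater than four, for a model without the divergence constraint. Tao \cite{Tao} proved blowup for an averaged Navier--Stokes equation in $\R^3$. His nonlinearity is not a transport term, and it does not have the local identity \eqref{e:energy}. The idea of adapting an operator to the desired singularity also appears in \cite{Tao2}. For linear parabolic systems, Mooney \cite{Mo} built self-similar solutions as singular as the energy estimates allow. The linear system \eqref{e:dd} was recently proposed as a testing ground for singularity formation in \cite{KW}.

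For the Navier--Stokes equations, Type~II blowup with a smooth force was obtained in \cite{OA}, with a simplified proof in \cite{LR}. An unforced, discretely self-similar blowup has been announced by Alp\"oge and Buckmaster, as reported in \cite{LR}. Rotated self-similar solutions are studied in \cite{PV}. We use none of these results. To our knowledge, neither a singularity of the form \eqref{e:ss} nor the sharpness of $\gamma=1/2$ has appeared in the literature for the class \eqref{e:law}.

The main difficulty is that the profile is a function of three variables, while we may only choose a function $m$ of two. The proof has three steps.

In Section~\ref{s:linear} we solve a linear problem: we find a drift for which \eqref{e:dd} has a solution of the form \eqref{e:ss}. A strong oscillating drift, together with the pressure, forces concentric spheres to rotate rigidly. A second drift then keeps their energy from escaping. The large drift limit is a vector analogue of the one in \cite{BHN}.

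In Section~\ref{s:memory} we express this drift in terms of the present and past values of $u$. After a Laplace transform in time, this amounts to a division.

In Section~\ref{s:remove} we remove the dependence on the past. A rapidly oscillating symbol sends a faint copy of $u$ far from the singular point. There it acts as a drift on the nearly stationary tail of the solution, and the disturbance it creates decays by diffusion. A second symbol with the opposite phase brings this disturbance back. The net effect is a delay. The resulting induction resembles the saturation method of control theory \cite{AS}.

Theorem~\ref{t:finite} is proved in Section~\ref{s:finite}.

\section{Preliminaries}\label{s:prelim}

We fix $\gamma\in[0,1/2)$ and set
\[
\beta=\frac{1+\gamma}2\in\Big[\frac12,\frac34\Big),\qquad \sigma=\beta+\frac12\in\Big[1,\frac54\Big),\qquad \frac3q=\frac32-\sigma .
\]
The Leray projector is $\PP$, and its symbol $\PP_\xi$ is the projection onto $\xi^\perp$. We write $(\nabla U)B=B\cdot\nabla U$. The Littlewood--Paley projection to frequency $r\in2^{\mathbb Z}$ is $P_r$, and $\cS_0$ is the set of fields with Fourier transform in $C_c^\infty(\R^3\setminus0)$. The weights $|y|^{\pm2\sigma}$ and $\jb y^{\pm2\sigma}$ are in $A_2$, so the Littlewood--Paley inequalities hold for them \cite{Ku}.

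The ansatz \eqref{e:ss} leads to
\[
\cA U+\PP(B\cdot\nabla U)=0,\qquad B=m(D)\Lambda^{-\gamma}U,\qquad \cA=-\Delta+\tfrac12y\cdot\nabla+\beta .
\]
The operator $\cA$ is injective on bounded fields, and is inverted by
\begin{equation}\label{e:inverse}
\cA^{-1}F(y)=\int_0^1(1-\tau)^{\beta-1}(e^{\tau\Delta}F)(\sqrt{1-\tau}\,y)\,d\tau .
\end{equation}
We define
\[
\cG=\cA^{-1}\PP,\qquad \cJ=-\Delta\cA^{-1},\qquad \cK_i=\Lambda^{-2\sigma}\cJ^i\quad(i\ge1).
\]
Then
\begin{equation}\label{e:J}
\widehat{\cJ F}(\xi)=2\int_1^\infty\lambda^{2-2\beta}|\xi|^2e^{-(\lambda^2-1)|\xi|^2}\widehat F(\lambda\xi)\,d\lambda ,
\end{equation}
so $\cJ$ and $\cK_i$ commute with all multipliers that are homogeneous of degree zero. Note that $\cK_1=\Lambda^{-\gamma}\cA^{-1}$. Writing $U=\cG F$, we need to solve
\begin{equation}\label{e:profile}
F+(\nabla\cG F)B=0,\qquad B=(m\PP)(D)\cK_1F .
\end{equation}

We use the spaces of real vector fields
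\[
H=\jb y^{-\sigma}L^2,\qquad H'=\jb y^{\sigma}L^2,\qquad Y=H'\cap L^q,\qquad Z=\jb y^{-2\sigma}Y\subset H .
\]
Drifts will lie in $Y$ and forces in $Z$. We have $L^4\cap L^q\subset Y$. The class $\cS_0$ is dense in $H$ and in $Z$, because the part of a Schwartz function at frequencies below $r$ has $Z$ norm $O(r^{3/2-\sigma})$.

Let $X$ be the Banach space of continuous matrix fields $V$ such that $\rho^{2\sigma}V(\rho z)$ converges uniformly on $|z|=1$ as $\rho\to\infty$. Its norm is $\sup\jb y^{2\sigma}|V|$. The limit, extended to be homogeneous of degree $-2\sigma$, is called the \emph{tail} $V_\infty$. Multiplication by $V\in X$ maps $Y$ to $Z$ and $H'$ to $H$.

\begin{lemma}[\bf The gradient estimate]\label{l:grad}
For $3<s<\infty$, the operator $\nabla\cG:\jb y^{-2\sigma}L^s\to X$ is compact. For $F\in C_c^\infty$, the tail of $\nabla\cG F$ is $\cT_1F$, where
\begin{equation}\label{e:tail}
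\cT_\nu F(y)=2\int_0^\infty t^{2\sigma-1}(\nabla e^{\nu\Delta}\PP F)(ty)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=\jb y^{-2\sigma}h$ with $\|h\|_{L^s}=1$. The kernel of $\nabla e^{\tau\Delta}\PP$ is bounded by a multiple of $k_\tau(x)=(\sqrt\tau+|x|)^{-4}$. Splitting the convolution at $\jb{x'}=\jb x/2$ and using $2\sigma<3$, we get
\[
|\nabla e^{\tau\Delta}\PP F(x)|\le C\jb x^{-2\sigma}\big[(k_\tau*|h|)(x)+\jb x^{-1}\big].
\]
We insert this in the gradient of \eqref{e:inverse}. Since $k_\tau*|h|\le C\tau^{-1/2-3/(2s)}$, the range $\tau\le\delta\le1/2$ contributes at most $C\delta^{1/2-3/(2s)}\jb y^{-2\sigma}$. For $\tau\ge\delta$ we write $y=\rho z$ with $|z|=1$, and $t=\sqrt{1-\tau}\,\rho$. This range contributes at most
\[
C_\delta\,\rho^{-2\sigma}\int_0^\rho t^{2\sigma-1}\jb t^{-2\sigma}\big[(k_1*|h|)(tz)+\jb t^{-1}\big]\,dt\le C_\delta\jb y^{-2\sigma},
\]
because $k_1*|h|$ is bounded and has bounded $L^s$ norm on every line. If $h$ is supported in $\{|x'|>R\}$, the bracket can be replaced by $C/R$ for $t\le R/2$, so the last constant tends to zero as $R\to\infty$.

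It remains to consider $\tau\ge\delta$ and $|x'|\le R$. There the kernel and its $x'$ derivatives are $O(\jb x^{-4})$. By dominated convergence in $t$, the response to a point force at $x'$ belongs to $X$ and depends continuously on $x'$. This part of the operator is therefore compact. The same change of variables gives \eqref{e:tail}.
\end{proof}

\begin{lemma}[\bf The operator $\cJ$]\label{l:J}
Let $i\ge1$.
\begin{enumerate}
\item[(i)] $\cJ$ is bounded on $H$, and $\|P_r\cJ F\|_H\le Cr^\beta\|F\|_H$ for $r\le1$.
\item[(ii)] If $M$ is a bounded matrix function on $S^2$, then $M(D)\cK_i:H\to Y$ is compact, with norm at most $C\|M\|_{L^\infty}$.
\item[(iii)] If $\widehat F$ is supported in a fixed compact subset of $\R^3\setminus0$, then $\|\cK_iF\|_Y\le C\|F\|_{L^4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Localized to $|\xi|\sim r$, the multiplier $|\xi|^2e^{-(\lambda^2-1)|\xi|^2}$ has norm at most $Cr^2e^{-c(\lambda^2-1)r^2}$ on $H$ and on $L^s$. The map $\widehat F\mapsto\widehat F(\lambda\,\cdot)$ has norm at most $\lambda^{\sigma-3/2}$ on $H$ and $\lambda^{3/s-3}$ on $L^s$. Since $\int_1^\infty\lambda r^2e^{-c(\lambda^2-1)r^2}d\lambda\le C$, formula \eqref{e:J} gives
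\[
\|P_r\cJ F\|_H\le C\sum_{r'\ge r/4}\Big(\frac r{r'}\Big)^{\beta}\|P_{r'}F\|_H,\qquad
\|P_r\Lambda^{-2\sigma}\cJ F\|_{L^s}\le C\sum_{r'\ge r/4}\Big(\frac r{r'}\Big)^{1-\frac3s}\|P_{r'}\Lambda^{-2\sigma}F\|_{L^s}.
\]
The first inequality shows that $\cJ$ is bounded on $H$. The second, iterated with $s=4$ and $s=q$, proves (iii). For $r\le1$ we also have $\int_1^\infty\lambda^{1-\beta}r^2e^{-c(\lambda^2-1)r^2}d\lambda\le Cr^\beta$, which completes (i).

Hardy's inequality in $\xi$ gives $\|P_rG\|_{L^2}\le Cr^\sigma\|P_rG\|_H$. By (i) and Bernstein's inequality,
\[
\|P_rM(D)\cK_iF\|_{L^s}\le C\|M\|_{L^\infty}\,r^{\frac32-\frac3s-2\sigma}\min(1,r^{\sigma+\beta})\,\|F\|_H .
\]
This is summable for $s=4$ and $s=q$. Each $P_r:H\to L^2$ is compact, and (ii) follows.
\end{proof}

\begin{defn}[\bf Chirps]
A \emph{chirp} is a pair $(a,\phi)$, where $a\in\cM$ and $\phi$ is a smooth, real, odd function, homogeneous of degree zero, defined on a conic neighborhood of $\supp a$ and satisfying $\det\nabla^2\phi\ne0$ there.
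\end{defn}

By homogeneity $\nabla^2\phi(\xi)\,\xi=-\nabla\phi(\xi)$, so $\nabla\phi\ne0$. The function $\xi_1/\xi_3+\xi_2^2/(2\xi_3^2)$ has gradient $e_1$ and invertible Hessian at $e_3$. After rotating, multiplying by a constant and extending oddly, we obtain a phase near any $\pm\omega$ with any prescribed nonzero value $\nabla\phi(\omega)\perp\omega$.

By stationary phase \cite[Ch.~VIII]{St}, if $g\in C_c^\infty(\R^3\setminus0)$, the inverse Fourier transform $K_N$ of $ae^{iN\phi}g$ satisfies, for $N\ge1$ and all $l$,
\begin{equation}\label{e:disp}
|K_N|\le CN^{-3/2},\qquad |K_N(x)|\le C_l(N+|x|)^{-l}\quad\text{unless } cN\le|x|\le N/c .
\end{equation}

\begin{lemma}[\bf Two Fredholm facts]\label{l:fred}
\begin{enumerate}
\item[(i)] Let $Z_1\subset Z_2$ be a dense continuous embedding of Banach spaces, and let $T$ be compact on both. If $x\in Z_2$ and $(1+T)x\in Z_1$, then $x\in Z_1$.
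\item[(ii)] Let $\mathsf P$ be a normed space with a dense subspace $\mathsf P_0$, and let $\cF:Z_1\times\mathsf P\to Z_1$ be $C^1$. Suppose that $\cF$ has a zero at which $D_x\cF-1$ is compact and $D\cF$ is onto. Then there are zeros $(x,e)$ arbitrarily close to it, with $e\in\mathsf P_0$, at which $D\cF$ maps $Z_1\times E$ onto $Z_1$ for a finite dimensional $E\subset\mathsf P_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernel in $Z_1$ is contained in the kernel in $Z_2$. By density, the annihilator of the range in $Z_2^*$ injects into the annihilator in $Z_1^*$. Both indices are zero, so both inclusions are equalities, and the claim follows.

(ii) The range of $D_x\cF$ has finite codimension. Hence a finite dimensional $E$ suffices for surjectivity, and we can move it into $\mathsf P_0$. We replace the parameter by a nearby element of $\mathsf P_0$ and apply the implicit function theorem on $Z_1\times E$.
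\end{proof}

\section{The linear problem}\label{s:linear}

For $B\in Y$ let $T_BF=(\nabla\cG F)B$. This operator is compact on $Z$ by Lemma~\ref{l:grad}.

Let $t\mapsto\cN(t)$ be an affine family of compact perturbations of the identity. We say that it has a \emph{simple zero} at $t_0$ if $\ker\cN(t_0)$ is a line $\R G$ and $\cN'(t_0)G$ is not in the range of $\cN(t_0)$. By the implicit function theorem, a simple zero persists under perturbations of the family that are small in norm, and $t_0$ and the normalized vector $G$ vary smoothly.

\begin{defn}[\bf Good pairs]
A tail $V_\infty$ is \emph{nondegenerate} if, for every $\omega\in S^2$, the matrices
\[
\PP_\omega\big(V_\infty(z)+V_\infty(-z)\big)\PP_\omega,\qquad z\in\omega^\perp\setminus0,
\]
span all endomorphisms of $\omega^\perp$. A pair of divergence-free fields $B,B_*\in Y$ is \emph{good} if $t\mapsto1+T_{B+tB_*}$ has a simple zero at $t=0$, and the tail of $\nabla\cG F$ is nondegenerate for $F$ spanning the kernel.
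\end{defn}

Nondegeneracy is an open condition in $C(S^2)$. Therefore, if $(B,B_*)$ is good and $(B',B_*')$ is a divergence-free pair close to it in $Y\times Y$, then $(B'+tB_*',B_*')$ is good for some small $t$.

\begin{prop}\label{p:linear}
There is a good pair of odd fields in $C_c^\infty(\R^3)$.
\end{prop}

In this section only, we replace $\Delta$ by $\nu\Delta$ in the definitions of $\cA$ and $\cG$. The rescaling $U(\sqrt\nu\,y)$, $\nu^{-1/2}B(\sqrt\nu\,y)$ brings us back to $\nu=1$. We write $\rho=|y|$ and $\BB_L=\{\rho<L\}$.

Let $L\ge2$ be so large that all drifts under consideration are supported in $\BB_L$. Let $E$ be the space of divergence-free fields in $H^1(\BB_L)$. We norm it by the minimum of $\sqrt\nu\|\nabla\tilde U\|_{L^2}$ over divergence-free extensions $\tilde U\in\dot H^1(\R^3)$. Its dual consists of the $H^{-1}$ forces supported in $\overline{\BB_L}$, modulo those with $\PP F=0$. We identify the dual with $E$ through the Riesz map, which is $(-\nu\Delta)^{-1}\PP$. For a smooth divergence-free $B$ supported in $\BB_L$, the operator $B\cdot\nabla$ is then compact and skew-adjoint on $E$. The map $\cT_\nu$ of \eqref{e:tail} is continuous from these forces to $C(S^2)$.

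We call $\Omega(\rho)\,e_3\times y$ a \emph{swirl}. Let $\pi$ be the orthogonal projection onto swirls, sphere by sphere. It is a weighted average of the action of $O(3)$, so it commutes with $\PP$ and $\cG$. Define
\[
\cV=\{U\in E:\ U\text{ is a constant plus a swirl in }\BB_1\}.
\]

Let $n_1=e_1$, $n_2=e_2$, $n_3=e_1+e_2$. Let $\chi_1,\chi_2,\chi_3$ be nonzero smooth periodic functions with disjoint supports, and let $w\in C^\infty(\R)$ be positive on $(0,1)$ and zero elsewhere. The fields
\[
B_k=k^{3/2}\sum_{j=1}^3w(\rho)\,\chi_j(k^{1/8}\rho)\cos(k\,n_j\cdot y)\;n_j\times y
\]
are smooth, odd and divergence-free.

\begin{lemma}[\bf The large drift limit]\label{l:large}
The contractions $R_k=(1+B_k\cdot\nabla)^{-1}$ and their adjoints converge strongly on $E$ to the orthogonal projection $R_\infty$ onto $\cV$.
\end{lemma}

\begin{proof}
Let $D_j=(n_j\times y)\cdot\nabla$. Fix $G\in E$ and put $U_k=R_kG$. Both $U_k$ and $B_k\cdot\nabla U_k=G-U_k$ are bounded in $E$. Let $U$ be a weak limit point of $U_k$.

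We first show that $U\in\cV$. For a vector field $\psi\in C_c^\infty(\BB_1\setminus0)$, the test fields
\[
k^{-2}\curl\big(\chi_j(k^{1/8}\rho)\sin(kn_j\cdot y)\,\psi\big)=k^{-1}\chi_j(k^{1/8}\rho)\cos(kn_j\cdot y)\,n_j\times\psi+O(k^{-15/8})
\]
are bounded in $E$, and they meet only the $j$th term of $B_k$. Pairing them with $k^{-1/2}B_k\cdot\nabla U_k$ gives
\[
\int w\,\chi_j^2(k^{1/8}\rho)\cos^2(kn_j\cdot y)\;D_jU_k\cdot(n_j\times\psi)\,dy\to0 .
\]
The oscillating factor is annihilated by $D_j$, and it converges weakly to a positive constant. We integrate by parts and use the strong $L^2$ convergence of $U_k$. This yields $n_j\times D_jU=0$ in $\BB_1$. In components,
\[
D_1U^3=D_2U^3=D_1U^2=D_2U^1=0,\qquad D_1U^1=D_2U^2 .
\]
On almost every sphere, therefore, $U^3$ is constant, $U^1=g_1(y_2)$, $U^2=g_2(y_1)$, and $-g_1'(y_2)=g_2'(y_1)$. Hence $U=a(\rho)+\Omega(\rho)e_3\times y$. Since $U$ is divergence-free, $a$ is constant.

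Next let $\varphi\in\cV$ have a smooth swirl part $\Omega\,e_3\times y$. Such fields are dense in $\cV$. In $\BB_1$ we have $D_j\varphi=\Omega y_3n_j$, so
\[
B_k\cdot\nabla\varphi=k^{1/2}\sum_j\alpha_j\nabla\sin(kn_j\cdot y),\qquad \alpha_j=w\,\chi_j(k^{1/8}\rho)\,\Omega\,y_3 .
\]
Modulo a gradient this is $-k^{1/2}\sum_j\sin(kn_j\cdot y)\nabla\alpha_j$, which is $O(k^{-1/4})$ in $H^{-1}$. Thus $\langle G-U_k,\varphi\rangle=-\langle U_k,B_k\cdot\nabla\varphi\rangle\to0$, and $U=R_\infty G$.

The convergence is strong because $\|U_k\|^2=\langle G,U_k\rangle\to\|U\|^2$. For the adjoints, replace $B_k$ by $-B_k$.
\end{proof}

\begin{lemma}[\bf Choice of the viscosity]\label{l:visc}
The operator $\Gamma=\cG-1$ is compact on $E$. Moreover, the following holds for all $\nu>0$ outside a discrete subset of $(0,\infty)$. If $F\in\cV^\perp$, $G\in E$ and $\cG F+G\in\cV$, then
\begin{equation}\label{e:N}
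\|F\|\le C_\nu\|G\|_{H^1(\BB_1)},
\end{equation}
with $C_\nu$ independent of $L$.
\end{lemma}

\begin{proof}
For forces $F$ in the unit ball, $\|e^{t\Delta}\PP F\|_{L^2}\le Ct^{-1/2}$ when $t\le1$, and $\|e^{t\Delta}\PP F\|_{L^\infty}\le Ct^{-3/2}$ when $t\ge1$. Similar bounds hold for complex $t$ in sectors. By \eqref{e:inverse}, $U=\nu\cG F$ is therefore bounded in $L^2_{loc}$ and holomorphic in $\operatorname{Re}\nu>0$. For real $\nu$,
\[
U(y)=\int_0^\nu(1-t/\nu)^{\beta-1}(e^{t\Delta}\PP F)(\sqrt{1-t/\nu}\,y)\,dt ,
\]
so $U'=U-(-\Delta)^{-1}\PP F$ tends to zero in $L^2_{loc}$ as $\nu\to+\infty$, uniformly in $F$. We also have $\Delta U'=\nu^{-1}(\frac12y\cdot\nabla+\beta)U$. Interior regularity, applied twice, gives the same boundedness, holomorphy and convergence for $U'$ in $H^2_{loc}$. In particular $\Gamma$ is compact.

Forces in $\cV^\perp$ can be taken to be supported in $\overline{\BB_1}$, so they form a space that depends on neither $L$ nor $\nu$. We give it the inner product $\int(-\Delta)^{-1}\PP F\cdot F'$. The form $\int\nu\cG F\cdot F'$ is then a holomorphic compact perturbation of the identity, and it is invertible for large $\nu$. By the analytic Fredholm theorem it is invertible outside a discrete set. Pairing $\cG F+G$ with $F'\in\cV^\perp$ gives \eqref{e:N}.
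\end{proof}

For a smooth divergence-free drift $W$ and $k\le\infty$, we set
\[
\cN_k(W)=1+\Gamma(1-R_k)+\cG\,(W\cdot\nabla)R_k .
\]
Since $R_k^*\to R_\infty$ strongly, and $\Gamma$ and $W\cdot\nabla$ are compact, $\cN_k(W)\to\cN_\infty(W)$ in norm. For finite $k$,
\begin{equation}\label{e:Nk}
\cN_k(W)=\big(1+\cG\,(B_k+W)\cdot\nabla\big)R_k .
\end{equation}
For $U\in\cV$ and $F\in\cV^\perp$,
\[
\cN_\infty(W)(U+F)=U+\cG(F+W\cdot\nabla U).
\]
By the tail of an element $G$ of the kernel of $\cN_k(W)$ we mean $-\cT_\nu\big((1-R_k)G+W\cdot\nabla R_kG\big)$.

\begin{lemma}[\bf The limit eigenfunction]\label{l:swirl}
There are $\nu$ satisfying \eqref{e:N}, an odd divergence-free $W_1\in C_c^\infty(\BB_1)$, and $t_0\in(0,1)$, such that $t\mapsto\cN_\infty(tW_1)$ has a simple zero at $t_0$. The component in $\cV$ of its kernel is a swirl with $\Omega\sim\rho^{-2\sigma}$ at infinity, and this relation can be differentiated.
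\end{lemma}

\begin{proof}
Let $W$ be supported in $\BB_1$, and suppose that $U+\cG(F+W\cdot\nabla U)=0$. The field $(1-\pi)U$ is constant in $\BB_1$, so $W\cdot\nabla U=W\cdot\nabla\pi U$. This force has mean zero, and hence $(1-\pi)(W\cdot\nabla U)\in\cV^\perp$. Also $\pi F=0$. Applying $1-\pi$ and \eqref{e:N}, we find
\[
U=\pi U,\qquad F=-(1-\pi)(W\cdot\nabla U).
\]
The kernel is thus identified with the bounded swirls that solve $\cA U+\pi(W\cdot\nabla U)=0$.

On the function $\Omega$, the operator $\pi(W\cdot\nabla)$ acts as a first order operator that is skew in $L^2(\rho^4d\rho)$. So it equals $\kappa\partial_\rho+\frac12\rho^{-4}(\rho^4\kappa)'$, where $\kappa(\rho)$ is the spherical mean of $W\cdot y/\rho$ with weight $y_1^2+y_2^2$. For
\[
W_1=\curl\big(\alpha(\rho)\,y\times\nabla(y_1^2+y_2^2-2y_3^2)\big),
\]
$\kappa$ is a nonzero multiple of $\rho\,\alpha(\rho)$. We choose $\alpha$ so that $\kappa=-\rho\chi/2$, where $\chi\in C_c^\infty(0,1)$, $0\le\chi\le1$, and $\chi=1$ on $[1/3,2/3]$.

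Let $a_t=\rho(1-t\chi)/2$, and let $\Delta_5$ be the radial Laplacian in $\R^5$. For $W=tW_1$ the equation becomes
\[
-\nu\Delta_5\Omega+a_t\Omega'+\tfrac12\rho^{-4}(\rho^4a_t)'\,\Omega=(\tfrac34-\beta)\,\Omega .
\]
The substitution $\Omega=\psi\exp\big(\int_0^\rho a_t/2\nu\big)$ turns it into
\[
\mathsf H_t\psi:=-\nu\Delta_5\psi+\frac{a_t^2}{4\nu}\,\psi=(\tfrac34-\beta)\,\psi .
\]
For $\rho>1$ we have Kummer's equation in the variable $\rho^2/4\nu$. One solution has $\Omega\sim\rho^{-2\sigma}$, and every independent one grows like a power of $\rho$ times $e^{\rho^2/4\nu}$. Hence $U$ is bounded exactly when $\psi\in L^2(\R^5)$.

The ground state energy of $\mathsf H_0$ is $5/4$. That of $\mathsf H_1$ is $O(\nu)$, since $a_1$ vanishes on $[1/3,2/3]$. We now use $\beta<3/4$, and take $\nu$ small and allowed by Lemma~\ref{l:visc}. Then the ground state energy equals $3/4-\beta$ at some $t_0\in(0,1)$, and the kernel there is a line.

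Suppose that the zero were not simple. Applying $\pi$ to the inhomogeneous equation, making the same substitution and pairing with $\psi$, we would get $\langle(\partial_t\mathsf H_t)\psi,\psi\rangle=0$. This is impossible, because $\partial_t\mathsf H_t=-\rho^2\chi(1-t\chi)/8\nu$ and $\psi>0$.
\end{proof}

The tail of this solution is $V^0=\nabla(\rho^{-2\sigma}e_3\times y)$, which is degenerate. We correct this with a small drift far away.

\begin{lemma}[\bf The tail]\label{l:tail}
There is an odd divergence-free $W\in C_c^\infty(\R^3)$ such that $t\mapsto\cN_\infty(W+tW_1)$ has a simple zero at $t=0$ with nondegenerate tail.
\end{lemma}

\begin{proof}
Consider the pairs $(\omega,A)$ with $A=\PP_\omega A\PP_\omega$ real and $|A|=1$. They form a compact manifold of dimension five. For a tail $V$, let $[V]_{\omega,A}$ be the function $A:V$ on the unit circle of $\omega^\perp$, modulo trigonometric polynomials of degree at most two. Then $[V^0]_{\omega,A}=0$. An even tail with $[V]_{\omega,A}\ne0$ for all pairs is nondegenerate.

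\emph{Step 1.} We find an odd divergence-free $\varphi\in C_c^\infty(\R^3\setminus0)$ with $[\cT_0(V^0\varphi)]_{\omega,A}\ne0$ for all pairs. It suffices to show that for each pair the linear map $\varphi\mapsto[\cT_0(V^0\varphi)]_{\omega,A}$ has infinite rank. Indeed, by compactness the rank is then at least six, for all pairs, on one finite dimensional space of fields. A smooth five-parameter family of subspaces of codimension six covers a null set.

Fix $(\omega,A)$. Choose a unit vector $z\perp\omega$, $z\ne\pm e_3$, with $A(\omega\times z)\ne0$. Let $\xi=\omega\times z+s\omega$, with $s\ne0$ chosen so that $\xi_3\ne0$. Then $\PP_\xi A\xi\ne0$. We have
\[
V^0(z)e=e_3\times\big(e-2\sigma(z\cdot e)z\big).
\]
Since $z\perp\xi$, $2\sigma\ne1$ and $\xi_3\ne0$, the map $\PP_\xi V^0(z)$ is invertible on $\xi^\perp$. So $A\xi\cdot\PP_\xi V^0(z)e\ne0$ for some $e\perp\xi$.

Let $\vartheta(y)=(\xi\cdot y)/(z\cdot y)$ and $\varphi_\lambda=\lambda^{-2}\curl(\psi\sin\lambda\vartheta)$, where $\psi$ is an even vector field supported near $\pm z$. The usual expansion of a pseudodifferential operator on an oscillating function gives
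\[
\nabla\PP(V^0\varphi_\lambda)=-\sin(\lambda\vartheta)\,\PP_{\nabla\vartheta}V^0(\nabla\vartheta\times\psi)\otimes\nabla\vartheta+O(\lambda^{-1}\jb y^{-4}).
\]
The phase $\vartheta$ is constant on rays and $\nabla\vartheta(z)=\xi$. Hence $A:\cT_0(V^0\varphi_\lambda)=\alpha\sin\lambda\vartheta+O(\lambda^{-1})$, with $\alpha(z)\ne0$ for a suitable $\psi$. On the circle these functions converge to zero weakly but not strongly, so they span an infinite dimensional space.

\emph{Step 2.} Let $W'=R\varphi(y/R)$ with $R$ large. The simple zero of Lemma~\ref{l:swirl} continues to one of $\cN_\infty(sW'+tW_1)$ at $t=t(s)$, with an even tail $V^s$. We differentiate the equation at $s=0$ and apply $1-\pi$. As in Lemma~\ref{l:swirl}, we obtain
\[
(1-\pi)\dot U=-\cG\big(F'+(1-\pi)(W'\cdot\nabla U)\big),\qquad F'\in\cV^\perp .
\]
Now $W'\cdot\nabla U=R^{-2\beta}G_R(y/R)$, with $G_R\to V^0\varphi$ in $C_c^\infty$. By \eqref{e:N}, $\|F'\|=O(R^{-2\beta})$. By scaling,
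\[
\cT_\nu(W'\cdot\nabla U)=\cT_{\nu/R^2}G_R\to\cT_0(V^0\varphi).
\]
The tail produced by a swirl force is a multiple of $V^0$. Hence, for a fixed large $R$, $[\partial_sV^s|_{s=0}]_{\omega,A}$ is bounded away from zero over all pairs. It follows that $V^s$ is nondegenerate for small $s\ne0$. We take $W=sW'+t(s)W_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
For large $k$, the family $t\mapsto\cN_k(W+tW_1)$ has a simple zero at some $t_k\to0$. The kernel vectors converge, so their tails converge and are eventually nondegenerate. Put $B=B_k+W+t_kW_1$ and $B_*=W_1$. By \eqref{e:Nk}, the family $1+\cG\,(B+tB_*)\cdot\nabla$ has a simple zero on $E$ at $t=0$. The correspondence $U=\cG F$, $F=-B\cdot\nabla U$, together with interior regularity, shows that $(B,B_*)$ is good.
\end{proof}

\section{Drift laws with memory}\label{s:memory}

We return to $\nu=1$. By a \emph{matrix symbol} we mean a complex matrix function on $S^2$ with $M=\PP M\PP$ and $M(-\omega)=\overline{M(\omega)}$. A \emph{law of order $j$} is an operator
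\[
\cB=\sum_{i=1}^jM_i(D)\cK_i ,
\]
where the $M_i$ are smooth matrix symbols and $M_1=m_1\PP$ with $m_1\in\cM$ scalar. Laws of order one are exactly those in \eqref{e:profile}. In the original variables, each further factor $\cJ$ acts as the causal average $|\xi|^2(\partial_t+|\xi|^2)^{-1}$.

For a symmetric open set $\cO\subset S^2$, let $\cL_j$ be the space of laws of order $j$ whose symbols have compact support in $\cO$. We set
\[
\cE(F,\cB)=F+(\nabla\cG F)\,\cB F .
\]
By Lemmas~\ref{l:grad} and~\ref{l:J}, $D_F\cE-1$ is compact on $Z$. We call a zero $(F,\cB)$ of $\cE$ a \emph{regular solution of order $j$} if $\cB$ has order $j$, the derivative $D\cE$ maps $Z\times\cL_j$ onto $Z$, and the tail of $\nabla\cG F$ is nondegenerate.

\begin{prop}\label{p:memory}
There are $\cO$ with $|\cO|<\eps$, a number $\kappa>0$, and a regular solution of some order $j$ such that $m_1=\kappa m_0$ and $M_2,\dots,M_j$ are supported in $\cO$.
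\end{prop}

We work with functions $\tf(\theta,\omega)\in\mathbb C^3$ on $\{\operatorname{Re}\theta\ge0\}\times S^2$ that are holomorphic for $\operatorname{Re}\theta>0$ and satisfy $\tf(\bar\theta,-\omega)=\overline{\tf(\theta,\omega)}$. Let $\cH^\infty$ consist of those for which all $(\theta\partial_\theta)^i\nabla_\omega^l\tf$ are continuous and decay faster than any power of $\theta$. Let $\cH^{k,\tau}$ be its completion in the norm
\[
\|\tf\|_{k,\tau}=\max_{i+l\le k}\ \sup\ \jb\theta^\tau\,|(\theta\partial_\theta)^i\nabla_\omega^l\tf| .
\]
We represent forces, velocities and drifts by
\begin{equation}\label{e:rep}
\widehat F(r\omega)=r^{2\beta-1}\tf(r^2,\omega),\qquad
\widehat U(r\omega)=r^{2\beta-3}\tg(r^2,\omega),\qquad
\widehat B(r\omega)=r^{-2}\tb(r^2,\omega).
\end{equation}
A dyadic decomposition gives $|F|\le C\|\tf\|_{10,10}\jb y^{-2\sigma-1}$ and $|B|\le C\|\tb\|_{10,10}\jb y^{-1}$. These bounds use only real $\theta$. In particular $\cH^{10,10}\subset Z$.

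For $\tau>1$, each $\tf\in\cH^{0,\tau}$ is a Laplace transform:
\[
\tf(\theta,\omega)=\int_0^\infty e^{-c\theta}\,\tilde\tf(c,\omega)\,dc,\qquad
\tilde\tf(c,\omega)=\frac1{2\pi}\int_\R e^{ics}\,\tf(is,\omega)\,ds .
\]
The density $\tilde\tf$ is bounded by $C\|\tf\|_{0,\tau}$, and it is smooth if $\tf\in\cH^\infty$. Let $\cD$ be the set of divergence-free drifts with $\tilde\tb\in C_c^\infty((0,\infty)\times S^2)$.

\begin{lemma}[\bf Density]\label{l:dense}
$\cH^\infty$ is dense in $Z$. Every odd divergence-free field in $C_c^\infty$ is a limit in $Y$ of odd drifts in $\cD$ whose support in $\omega$ has measure less than $\eps/2$.
\end{lemma}

\begin{proof}
For a field in $\cS_0$, the function $\tf$ or $\tb$ defined by \eqref{e:rep} for real $\theta$ lies in $C_c^\infty((0,\infty)\times S^2)$. Its product with $e^\theta$ is a smooth function of $e^{-\theta}\in[0,1]$, which we approximate by Bernstein polynomials. This produces finite sums of terms $e^{-l\theta}\tf_l(\omega)$ with $l\ge1$. We then mollify in the exponent $l$. The approximations converge in the Schwartz topology of $[0,\infty)\times S^2$, and hence in $Z$, respectively $Y$. They preserve parity and the divergence condition.

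It remains to shrink the support of $B\in\cD$. Take finitely many chirps $(a_l,\phi_l)$ such that the $a_l$ form an even partition of unity. Let $\chi$ be smooth, even and $2\pi$-periodic, with mean one and support of small density. We multiply $\tb$ by $\sum_la_l\,\chi(N\phi_l)$. Since $\nabla\phi_l\ne0$, the new support has small measure for large $N$. The bound \eqref{e:disp}, interpolated with the $L^2$ bound and rescaled, gives for $n\ne0$ and $s>3$
\[
\|(a_le^{inN\phi_l})(D)B\|_{L^s}\le C|nN|^{\frac3s-\frac32}\sum_rr^{1-3/s}\jb r^{-2}.
\]
Expanding $\chi$ in a Fourier series, we conclude that the new drifts converge to $B$ in $L^4\cap L^q$.
\end{proof}

In the representation \eqref{e:rep}, formula \eqref{e:J} becomes $\cJ\tf(\theta)=\int_0^\infty e^{-a}\tf(\theta+a)\,da$. So $\cJ$ multiplies $\tilde\tf$ by $x=1/(1+c)$, and $U=\cG F$ corresponds to $\tg=\PP\cJ\tf$.

For a smooth function $h(x,\omega)$ on $[0,1]\times S^2$ that vanishes at $x=0$, let $h(\cJ)$ denote multiplication of $\tilde\tf$ by $h$. We claim that
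\begin{equation}\label{e:filter}
\|h(\cJ)\|_{\cH^{k,\tau}\to\cH^{k,\tau}}\le C\|h\|_{C^K},\qquad K=K(k,\tau).
\end{equation}
Indeed, as a function of $c$, $h$ extends to $\R$ with all derivatives in $L^2$. Hence $h(\cJ)\tf=\int\check h(s)\,\tf(\theta+is)\,ds$ with $\jb s^\tau\check h\in L^1$. The commutator of $\theta\partial_\theta$ with $h(\cJ)$ is the operator of the same kind associated with $x(1-x)\partial_xh$, and \eqref{e:filter} follows.

For divergence-free $B$, the force $B\cdot\nabla U$ is represented by
\begin{equation}\label{e:Q}
Q(\tb,\tg)(\theta,\omega)=\frac i{(2\pi)^3}\int_{\R^3}\frac{\omega\cdot\tb(\theta|\eta|^2,\eta)}{|\eta|^2}\;\frac{\tg(\theta|\omega-\eta|^2,\omega-\eta)}{|\omega-\eta|^{3-2\beta}}\,d\eta .
\end{equation}
The integral converges absolutely, as in the estimates of Le Jan and Sznitman \cite{LJS}.

\begin{lemma}[\bf The advection term]\label{l:Q}
For $\tau\ge0$, $Q$ is a bounded bilinear map on $\cH^{k,\tau}$. If one argument is fixed in $\cH^\infty$, then $Q$ maps $\cH^{k,\tau}$ to $\cH^{k,\tau+1/2}$, and its composition with $\cJ$ in the other argument is compact on $\cH^{k,\tau}$.
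\end{lemma}

\begin{proof}
$Q$ obeys the Leibniz rule for $\theta\partial_\theta$ and for infinitesimal rotations, so we may take $k=0$. One of $|\eta|$ and $|\omega-\eta|$ is at least $1/2$, which gives the first claim. If one factor decays rapidly, we gain
\[
\int|\eta|^{-2}\jb{\theta|\eta|^2}^{-2}d\eta\le C|\theta|^{-1/2}\qquad\text{or}\qquad\int|\eta|^{2\beta-3}\jb{\theta|\eta|^2}^{-2}d\eta\le C|\theta|^{-\beta}.
\]
For compactness, note that $\partial_\theta\cJ\tf=\cJ\tf-\tf$. So $\cJ$ maps bounded sets to sets that are equicontinuous in $\theta$. By the commutator formula, this remains true for derivatives of order at most $k$. We use the frequency of the variable factor as the variable of integration. The rest of the integrand is then a continuous function of $(\theta,\omega)$ with values in $L^1$. Thus the image is equicontinuous, and the Arzel\`a--Ascoli theorem and the gain in decay finish the proof.
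\end{proof}

By Proposition~\ref{p:linear} and Lemma~\ref{l:dense}, there is a good pair $(B,B_*)$ of odd fields in $\cD$ whose densities are supported in a compact set $\mathsf K\subset(0,\infty)\times\cO$, with $|\cO|<\eps$. We take $\mathsf K$ to be symmetric in $\omega$ and to be the closure of a smooth open set.

By Lemmas~\ref{l:Q} and~\ref{l:fred}(i), the kernel element $\tf$ belongs to $\cH^\infty$, and the zero is simple in every $\cH^{k,\tau}$. The field $U=\cG F$ has a definite parity because the kernel is a line. It is odd because its tail is nondegenerate.

\begin{lemma}[\bf Nonvanishing]\label{l:nonvanish}
After an arbitrarily small perturbation of $B$ in $\cD$, with density supported in $\mathsf K$, the pair is still good and $\tilde\tg$ has no zeros on $\mathsf K$.
\end{lemma}

\begin{proof}
Each small perturbation $\dot\tb$ determines a good pair $(B+\dot B+tB_*,B_*)$ and a normalized kernel element. The density $\tilde\tg$ is a section of the bundle $\omega^\perp\otimes\mathbb C$, which has real rank four, over the three dimensional set $\mathsf K$. By compactness and Sard's theorem, it is enough to show that at each $(c_0,\omega_0)\in\mathsf K$ the derivative of $\tilde\tg(c_0,\omega_0)$ with respect to $\dot\tb$ is onto.

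Let $e\perp\omega_0$ be a real unit vector, and let $\psi\in C_c^\infty(\R^3;\mathbb C)$. Near $\omega_0$ we take the density of $\dot\tb$ to be
\[
\psi\Big(\frac{\omega_0-\sqrt{c_0/c}\;\omega}{\delta}\Big)\,\PP_\omega e ,
\]
and near $-\omega_0$ we define it by conjugation. There is an open half-space such that, for $\psi$ supported in it and $\delta$ small, this density is supported in $\mathsf K$. The function $\dot\tb$ is supported in a double cone of aperture $C\delta$, and $|\dot\tb|\le C\delta\jb{\delta\theta}^{-2}$.

Let $Q_\delta=Q(\dot\tb,\tg)$, and fix $\tau\in(1/2,2-2\beta)$. In \eqref{e:Q} we have $|\omega\cdot\dot\tb|\le\min(1,|\omega-\eta|)\,|\dot\tb|$. Integrating over the cone and using $2\beta-2\ge-1$, we obtain
\[
\|Q_\delta\|_{0,\tau}\le C\delta^{3-\tau}|\log\delta|=o(\delta^{2\sigma}).
\]
The linearized equation is $(1+T_B)\dot\tf+\dot t\,T_{B_*}\tf=-Q_\delta$. Since the zero is simple, $\|\dot\tf\|_{0,\tau}+|\dot t|=o(\delta^{2\sigma})$. By Lemma~\ref{l:Q}, $\|\dot\tf+Q_\delta\|_{0,\tau+1/2}=o(\delta^{2\sigma})$. As $\tau+1/2>1$, the variation of $\tilde\tg(c_0,\omega_0)$ is
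\[
-(1+c_0)^{-1}\,\PP_{\omega_0}\tilde Q_\delta(c_0,\omega_0)+o(\delta^{2\sigma}).
\]

We write $\tilde Q_\delta(c_0,\omega_0)$ as an integral in $s$ and $\eta$, with $\theta=is$. On the cone $|\omega_0\cdot\dot\tb|\le C\delta|\dot\tb|$, so the integrand is at most
\[
C\delta^2\jb{\delta s}^{-2}|\eta|^{-2}|\omega_0-\eta|^{2\beta-3}.
\]
The region $|\omega_0-\eta|\ge R\delta$ therefore contributes $O(R^{2\beta-2}\delta^{2\sigma})$. In the remaining region, dominated convergence lets us replace the first argument of $\tg$ by zero. The $s$ integral then equals $|\eta|^{-2}$ times the density of $\dot\tb$ at $c=c_0/|\eta|^2$. With $\eta=\omega_0-\delta\zeta$, we find
\[
\delta^{-2\sigma}\tilde Q_\delta(c_0,\omega_0)\to\frac i{(2\pi)^3}\int\psi(\zeta)\,(\zeta\cdot e)\,|\zeta|^{2\beta-3}\,\tg(0,\zeta)\,d\zeta .
\]
Hence the range of the derivative contains the complex span of the vectors $\PP_{\omega_0}\tg(0,\zeta)$ with $\zeta$ in a half-space. Since $U$ is odd, we may take all $\zeta$. The Fourier transform of the tail is $i|\zeta|^{2\beta-3}\tg(0,\zeta)\otimes\zeta$. If a nonzero vector in $\omega_0^\perp\otimes\mathbb C$ annihilated this span, it would annihilate the tail from the left, contradicting nondegeneracy.
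\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:memory}]
We take the pair given by Lemma~\ref{l:nonvanish}. Let $\mathsf P$ be the space of functions $h=x^2h_1$, where $h_1(x,\cdot)$ is a smooth family of matrix symbols with compact support in $[0,1]\times\cO$. We norm it by $\|h_1\|_{C^K}$ with $K=K(10,10)$. On $\cH^{10,10}\times\mathsf P$ define
\[
\cF(\tf',h)=\tf'+Q\big(h(\cJ)\tf',\PP\cJ\tf'\big).
\]
If $\tb'\in\cD$ has density supported in $\mathsf K$, then
\[
h[\tb']=x\,\frac{\tilde\tb'\otimes\overline{\tilde\tg}}{|\tilde\tg|^2}
\]
belongs to $\mathsf P$, and $h[\tb'](\cJ)\tf=\tb'$. So $\cF(\tf,h)=0$ for $h=h[\tb]$. At this zero, $D_\tf\cF-1$ is compact by Lemma~\ref{l:Q}.

Given $\mathsf w\in\cH^\infty$, we can solve $(1+T_B)\dot\tf+t\,T_{B_*}\tf=\mathsf w$ with $\dot\tf\in\cH^\infty$. The variation $\dot h=h[t\tb_*-h(\cJ)\dot\tf]$ then gives $D\cF(\dot\tf,\dot h)=\mathsf w$. The range of $D\cF$ is dense and contains a closed subspace of finite codimension, so $D\cF$ is onto.

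Polynomials in $x$ are dense in $\mathsf P$. By Lemma~\ref{l:fred}(ii), there is a nearby zero with $h=\sum_{i=2}^jM_ix^i$, at which the derivative is onto using only finitely many polynomial variations. We take $j$ at least as large as their degrees. By the implicit function theorem, such a zero persists when $\kappa m_0\PP x$ is added to $h$, with $\kappa>0$ small.

This is a zero of $\cE$ for a law of the required form, and its tail is nondegenerate. The range of $D\cE$ contains $\cH^{10,10}$, which is dense in $Z$, so $D\cE$ is onto.
\end{proof}

\section{Removing the memory}\label{s:remove}

To a chirp $(a,\phi)$ we associate the operators
\[
S_N=N^\sigma(ae^{iN\phi}\PP)(D).
\]

\begin{lemma}[\bf Estimates for chirps]\label{l:chirp}
Let $i,l\ge1$.
\begin{enumerate}
\item[(a)] $\|S_N\Lambda^{-2\sigma}G\|_Y\le C\|G\|_H$, uniformly in $N$. In particular the operators $S_N\cK_i:H\to Y$ are uniformly bounded.
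\item[(b)] For $F\in H$, $S_N\cK_iF\to0$ in $L^q+L^{2q}$, and hence weakly in $Y$.
\item[(c)] If $F_N\rightharpoonup0$ in $H$, then the sequence $S_N\cK_iF_N$ is precompact in $H'$.
\item[(d)] Let $S_N'$ be associated with a second chirp $(a',\phi')$, and let $V\in X$ and $F\in H$. Then $S_N'\cK_l(V\,S_N\cK_iF)$ converges in $Y$. The limit is zero if $\nabla(\phi+\phi')\ne0$ on $\supp(aa')$. If $\phi'=-\phi$, the limit is
\[
M(D)\cK_{i+l}F,\qquad M(\omega)=aa'\,\PP_\omega V_\infty(-\nabla\phi(\omega))\PP_\omega .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{e:disp}, the operator $N^{-\sigma}P_1S_N\Lambda^{-2\sigma}$ has norm $O(N^{-3/2})$ from $L^1$ to $L^\infty$, and it is uniformly bounded on $L^2$. By real interpolation, its norm from $L^{q',2}$ to $L^{q,2}$ is $O(N^{3/q-3/2})=O(N^{-\sigma})$. Since $|y|^{-\sigma}\in L^{3/\sigma,\infty}$, H\"older's inequality in Lorentz spaces gives, for $r=1$,
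\[
\|P_rS_N\Lambda^{-2\sigma}G\|_{L^q}+\big\||y|^{-\sigma}P_rS_N\Lambda^{-2\sigma}G\big\|_{L^2}\le C\big\||y|^\sigma G\big\|_{L^2}.
\]
This inequality is scale invariant, so it holds for all $r$. We may replace $G$ on the right by its part at frequencies comparable to $r$. Summing with the Littlewood--Paley inequalities proves (a).

(b) If $G\in\cS_0$, then $\|S_N\Lambda^{-2\sigma}G\|_{L^{2q}}\le CN^{-3/(2q)}$ by \eqref{e:disp}. The claim follows from (a) and density.

(c) Let $0\le w_1,w_2\le\jb y^{-\sigma}$. We claim that
\begin{equation}\label{e:weights}
\|w_1P_rS_N\Lambda^{-2\sigma}w_2\|_{L^2\to L^2}\le C(r^{-\sigma}+r^{-2\sigma})\big(\|w_1\|_{L^\infty}+\|w_2\|_{L^\infty}\big).
\end{equation}
To see this, split each weight at $|y|=cN/(2r)$. The outer parts are $O((r/N)^\sigma)$, and the operator between the weights has norm $O(N^\sigma r^{-2\sigma})$. Between the two inner parts only the kernel on $|x|\le cN/r$ matters. Its $L^1$ norm there is $O(r^{-2\sigma})$ by \eqref{e:disp}. This proves \eqref{e:weights}.

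By \eqref{e:weights} for $r\ge1$, and by (a) and Lemma~\ref{l:J}(i) for $r\le1$,
\[
\|P_rS_N\cK_iF_N\|_{H'}\le C\min(r^\beta,r^{-\sigma}).
\]
It is therefore enough to treat one block. Let $G_N$ be the part of $\cJ^iF_N$ at frequencies comparable to $r$. It is bounded in $H$ and tends to zero in $L^2_{loc}$. Using \eqref{e:weights} again,
\[
\|\mathbf 1_{|y|>R}\,P_rS_N\Lambda^{-2\sigma}G_N\|_{H'}\le C_r\|\mathbf 1_{|y|\le R}\,G_N\|_H+C_rR^{-\sigma}.
\]
So no mass escapes to infinity. The block is bounded in $H'$ and has bounded spectrum, so it is also locally precompact.

(d) Put $G=\cJ^iF$, so that $\cK_{i+l}F=\cK_lG$. By (a) and Lemma~\ref{l:J}(ii), we may replace $G$ by an element of $\cS_0$. Then $S_N\Lambda^{-2\sigma}G$ has $L^2$ norm $O(N^\sigma)$, and it is negligible outside $cN\le|y|\le N/c$.

Choose a matrix function $v$ with $\widehat v\in C_c^\infty$ and $|v-V_\infty|\le\delta$ on $c\le|z|\le1/c$. Replacing $V$ by $N^{-2\sigma}v(y/N)$ changes $VS_N\Lambda^{-2\sigma}G$ by at most $C\delta+o(1)$ in $H$. By (a), it changes the whole expression by as much in $Y$. After this replacement the expression equals $\cK_lG_N$, where, with $g=a\PP|\xi|^{-2\sigma}\widehat G$,
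\begin{align*}
\widehat{G_N}(\xi)&=a'e^{iN\phi'(\xi)}\,\PP_\xi\int\widehat v(\eta)\,e^{iN\phi(\xi-\eta/N)}g(\xi-\eta/N)\,\frac{d\eta}{(2\pi)^3}\\
&=e^{iN(\phi+\phi')(\xi)}\,a'\,\PP_\xi\,v(-\nabla\phi(\xi))\,g(\xi)+O(N^{-1}).
\end{align*}
These functions are supported in a fixed compact subset of $\R^3\setminus0$. By Lemma~\ref{l:J}(iii), we only need the limit of $G_N$ in $L^4$.

If $\phi'=-\phi$, we use $V_\infty(-\nabla\phi(\xi))=|\xi|^{2\sigma}V_\infty(-\nabla\phi(\xi/|\xi|))$ and let $\delta\to0$. In the other case the Hessian of $\phi+\phi'$ is a nonzero matrix, by homogeneity. Van der Corput's lemma \cite[Ch.~VIII]{St} gives $\|G_N\|_{L^\infty}=O(N^{-1/2})$. Since $G_N$ is bounded in $L^2$, it tends to zero in $L^4$.
\end{proof}

\begin{prop}[\bf Reduction of the order]\label{p:reduce}
Let $(F,\cB)$ be a regular solution of order $j\ge2$, with $M_j$ supported in $\cO$. Let $\cB^-$ be the sum of the first $j-1$ terms of $\cB$. Then there is a regular solution of order $j-1$ whose law lies in $\cB^-+\cL_{j-1}$, and whose first symbol is arbitrarily close to $m_1$ in $H^{-2}(S^2)$.
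\end{prop}

\begin{proof}
Let $V=\nabla\cG F$. Choose finitely many variations in $\cL_j$ that suffice to make $D\cE$ onto. Let $E^-\subset\cL_{j-1}$ be the span of their parts of order $j-1$. Let $\Sigma\subset\cO$ be a compact symmetric set that contains the supports of their top symbols and of $M_j$.

\emph{Step 1: the phases.} By nondegeneracy, near each pair $\pm\omega\in\Sigma$ there are four phases for which the matrices $\PP(V_\infty(\nabla\phi)+V_\infty(-\nabla\phi))\PP$ form a basis. Using an even partition of unity of the form $\sum a^2=1$ on $\Sigma$, we obtain finitely many chirps $(a_l,\phi_l)$, supported in $\cO$, with the following property. For continuous functions $\mu=(\mu_l)$ with $\mu_l(-\omega)=\overline{\mu_l(\omega)}$, and for $V'\in X$, set
\[
M[\mu,V']=-\sum_la_l^2\,\mu_l\;\PP\big(V'_\infty(\nabla\phi_l)+V'_\infty(-\nabla\phi_l)\big)\PP .
\]
Then every continuous matrix symbol supported in $\Sigma$ equals $M[\mu,V]$ for some $\mu$ supported in $\Sigma$.

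Multiplying the phases by positive constants does not affect this property. We may thus assume that $\nabla\phi_l\ne\pm\nabla\phi_{l'}$ on $\supp(a_la_{l'})$ for $l\ne l'$.

\emph{Step 2: the limit equation.} For a parameter $e=(\cB',\mu)$ with $\cB'\in E^-$, define
\[
\cF_\infty(G,e)=G+(\nabla\cG G)\big(\cB^-+\cB'+M[\mu,\nabla\cG G](D)\,\cK_j\big)G .
\]
This is a bounded polynomial map into $Z$, and $D_G\cF_\infty-1$ is compact. It vanishes at $G=F$, $\cB'=0$, with $\mu$ supported in $\Sigma$ and chosen so that $M[\mu,V]=M_j$.

Its derivative there is onto. Indeed, compared with $D\cE$ it has one additional term, which comes from the symbol $M[\mu,\nabla\cG\dot G]$. This symbol is continuous and supported in $\Sigma$, so it can be cancelled by a variation of $\mu$.

By Lemma~\ref{l:fred}(ii), there is a nearby zero $(G_*,e_*)$ with smooth $\mu$, at which $D\cF_\infty$ maps $Z\times E$ onto $Z$. Here $E$ is a finite dimensional space of smooth parameters. From now on $e$ ranges over $e_*+E$. We choose a bounded linear map $\ell:Z\times E\to\R^{\dim E}$ such that $(D\cF_\infty(G_*,e_*),\ell)$ is an isomorphism.

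\emph{Step 3: approximate solutions.} Define the laws
\[
\cC_N(e)=N^\sigma\sum_l\Big[(a_le^{iN\phi_l}\PP)(D)\,\cK_{j-1}+(a_l\mu_le^{-iN\phi_l}\PP)(D)\,\cK_1\Big].
\]
All their symbols are scalar multiples of $\PP$, so they belong to $\cL_{j-1}$, also when $j=2$. Set
\[
\cF_N(G,e)=\cE\big(G,\cB^-+\cB'+\cC_N(e)\big),\qquad \Phi_N(G,e)=G-(\nabla\cG G)\,\cC_N(e)G .
\]
By Lemmas~\ref{l:grad} and~\ref{l:chirp}(a), these are polynomial maps whose coefficients are bounded uniformly in $N$.

Fix $(G,e)$. By Lemma~\ref{l:chirp}(b), $\Phi_N\rightharpoonup G$ in $Z$. By compactness, $\nabla\cG\Phi_N\to\nabla\cG G$ in $X$ and $(\cB^-+\cB')(\Phi_N-G)\to0$ in $Y$. By Lemma~\ref{l:chirp}(d),
\[
\cC_N(e)\Phi_N=\cC_N(e)G+M[\mu,\nabla\cG G](D)\,\cK_jG+o(1)\quad\text{in }Y .
\]
Only the products of terms with opposite phases survive, and the two possible orders give $V_\infty(\pm\nabla\phi_l)$. When we substitute into $\cF_N$, the two terms $(\nabla\cG G)\cC_N(e)G$ cancel. Therefore
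\begin{equation}\label{e:consistent}
\cF_N(\Phi_N(G,e),e)\to\cF_\infty(G,e)\quad\text{in }Z .
\end{equation}
In particular, $(\Phi_N(G_*,e_*),e_*)$ is an approximate zero of $\cF_N$.

\emph{Step 4: uniform invertibility.} Let $\mathsf L_N$ be the derivative of $\cF_N$ at this approximate zero. We claim that $(\mathsf L_N,\ell)$ is bounded below, uniformly for large $N$. If not, along a subsequence there are unit vectors $(x_N,\dot e_N)\rightharpoonup(x,\dot e)$ whose images tend to zero. Then $\ell(x,\dot e)=0$.

Polynomials of bounded degree that converge pointwise have convergent directional derivatives. Hence $x_N'=D\Phi_N(G_*,e_*)(x,\dot e)$ converges weakly to $x$, and \eqref{e:consistent} gives $\mathsf L_N(x_N',\dot e)\to D\cF_\infty(x,\dot e)$. Put $z_N=x_N-x_N'$, so that $z_N\rightharpoonup0$. The compact terms of $\mathsf L_N(z_N,0)$ tend to zero, and we are left with
\begin{equation}\label{e:z}
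z_N+(\nabla\cG G_*)\,\cC_N(e_*)z_N\to-D\cF_\infty(x,\dot e)\quad\text{in }Z .
\end{equation}
By Lemma~\ref{l:chirp}(c), the second term is precompact in $H$. So $z_N$ is precompact in $H$, and therefore tends to zero in $H$. By Lemma~\ref{l:chirp}(a), the second term now tends to zero in $Z$. Then \eqref{e:z} shows that $z_N$ converges in $Z$, necessarily to zero, and that $D\cF_\infty(x,\dot e)=0$. It follows that $(x,\dot e)=0$, so $x_N=z_N\to0$ and $\dot e_N\to0$. This is a contradiction.

\emph{Step 5: conclusion.} The operators $(\mathsf L_N,\ell)$ have index zero, so they are uniformly invertible. For large $N$, the inverse function theorem gives an exact zero $(G_N,e_N)$ of $\cF_N$ at distance $o(1)$ from the approximate one. The derivative there is still onto. Since $\nabla\cG G_N\to\nabla\cG G_*$, which is close to $V$, the tail is nondegenerate. We have found a regular solution of order $j-1$.

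Its first symbol differs from $m_1$ by the first symbol of a small element of $E^-$, and by terms $N^\sigma ae^{\pm iN\phi_l}$ with $a$ bounded in $C^2$. Two integrations by parts show that these terms are $O(N^{\sigma-2})$ in $H^{-2}(S^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We start from Proposition~\ref{p:memory} and apply Proposition~\ref{p:reduce} $j-1$ times. This gives a regular solution $F$ of order one, such that $m_1-\kappa m_0$ is supported in $\cO$ and has $H^{-2}$ norm less than $\kappa\eps$. Set $m=m_1/\kappa$ and $U=\kappa\cG F$. Then $\kappa F$ solves \eqref{e:profile}. The field $U$ is not zero, since the tail of $\nabla U$ is nondegenerate.

Lemma~\ref{l:grad} gives $|\nabla U|\le C\jb y^{-2-\gamma}$. By \eqref{e:inverse} we have $U\in L^q$, so integrating the gradient from infinity gives \eqref{e:decay}. Formula \eqref{e:inverse} also shows that \eqref{e:ss} is a mild solution with bounded velocity and drift. It is therefore smooth.

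Finally, Lemma~\ref{l:fred}(ii) applied to this regular solution lets us replace $m$ by a nearby polynomial in $\omega$. This is the variant stated after Theorem~\ref{t:finite}.
\end{proof}

\section{Solutions of finite energy}\label{s:finite}

The self-similar solution has finitely many unstable directions in $L^4$. Its stable manifold must then contain compactly supported data.

\begin{proof}[Proof of Theorem~\ref{t:finite}]
We work with divergence-free fields in $L^4$. The operator $m(D)\Lambda^{-\gamma}$ maps $L^4$ to $L^s$, where $1/s=1/4-\gamma/3$. Moreover
\[
\|e^{t\Delta}\PP(b\cdot\nabla v)\|_{L^4}\le Ct^{-\frac12-\frac3{2s}}\|b\|_{L^s}\|v\|_{L^4},\qquad \frac12+\frac3{2s}\le\frac78 .
\]
So the system is locally well posed in $L^4$. By the usual bootstrap, a solution with smooth compactly supported datum stays in every $H^k$ for as long as it exists in $L^4$.

Let $\bar u$ be the self-similar solution, so that $\bar u(0)=U\in L^4$. For $v$ near $U$, the solution $u$ with datum $v$ exists on $[0,3/4]$ and depends smoothly on $v$. Define
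\[
\Psi(v)(y)=2^{-2\beta}u(y/2,3/4).
\]
Then $\Psi(U)=U$.

The linearized equation has the form $w=e^{t\Delta}w_0+\mathsf Dw$, where $\mathsf D$ is a Volterra operator on $C([0,3/4];L^4)$. The map $w_0\mapsto\mathsf D(e^{t\Delta}w_0)$ is compact. Indeed, if $w_0\rightharpoonup0$, then $e^{t\Delta}w_0$ and its drift tend to zero locally uniformly for each $t>0$. Their products with the drift of $\bar u(t)$ and with $\bar u(t)$ thus tend to zero in norm, and dominated convergence applies.

Consequently $D\Psi(U)$ is a compact perturbation of the rescaled heat flow, whose norm is at most $2^{3/4-2\beta}<1$. Choose $\mu\in(2^{3/4-2\beta},1)$ so that $D\Psi(U)$ has no spectrum on $|z|=\mu$. The spectrum outside this circle consists of eigenvalues of finite total multiplicity $d$. By the strong stable manifold theorem \cite[\S5]{HPS}, there is a $C^1$ manifold of codimension $d$ through $U$ on which
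\[
\|\Psi^n(v)-U\|_{L^4}\le C\mu^n\qquad\text{for all }n\ge0 .
\]

Near $U$, this manifold is the zero set of a submersion $\Theta$ into $\R^d$. Divergence-free test fields are dense, so $D\Theta(U)$ is invertible on some $d$-dimensional space of test fields. We take a test field close to $U$ and correct it within this space, by the implicit function theorem. This gives $u_0\in C_c^\infty$ on the manifold.

Undoing the scaling, the solution with datum $u_0$ exists on $[0,1)$. It satisfies the stated estimate at the times $1-4^{-n}$, with $4^{-\delta}=\mu$. At the intermediate times the estimate follows from the Lipschitz dependence of the flow on the datum.
\end{proof}

\end{document}
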